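# Non-trivial contact mapping classes of standard spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the contactomorphism group of the standard contact sphere $S^{2n+1}$ is disconnected for infinitely many $n$, and that these $n$ occur with bounded gaps. The contactomorphisms obtained do not extend to symplectomorphisms of the standard filling.

## 1 Introduction

Let $\mathrm{Diff}(V,\xi)$ be the group of coorientation-preserving contactomorphisms of a closed contact manifold. Its group of components, the contact mapping class group, is known to be non-trivial in many cases. Smoothly trivial classes of infinite order were found on $S^2\times S^1$ by Gompf and by Ding and Geiges [Go, DG], and on $S^{2n}\times S^1$ by Gironella [Gi]. Classes detected by rigid methods appear in [MN] and, in dimension 3, in [FM].

These examples all depend on the global topology of the manifold. They leave open the basic local question: is the contactomorphism group of the standard sphere connected?

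For $S^3$ the answer is yes, by a theorem of Eliashberg [El]. In higher dimensions, the unitary group is known to contribute to the higher homotopy groups [CS]. The work closest to ours is that of Casals, Keating and Smith [CKS], who realize exotic diffeomorphisms by families of contactomorphisms of *overtwisted* spheres. As far as we know, no standard sphere has been shown to have a non-trivial contact mapping class.

Let $\lambda_0$ be the radial Liouville form on $\mathbb C^{n+1}$. A contactomorphism $\psi$ of $(S^{2n+1},\xi_{std})$ has a unique lift to a diffeomorphism of $\mathbb C^{n+1}\setminus0$ preserving $\lambda_0$. We say that $\psi$ *extends* if this lift agrees, outside a compact set, with a symplectomorphism of $\mathbb C^{n+1}$. Every contactomorphism isotopic to the identity extends, as one sees by cutting off a homogeneous Hamiltonian near the origin.

**Theorem 1.** *There is an integer $C$ such that, among any $C$ consecutive positive integers, there is an $n$ for which $(S^{2n+1},\xi_{std})$ has a contactomorphism that does not extend. In particular, $\pi_0\mathrm{Diff}(S^{2n+1},\xi_{std})\neq0$ for infinitely many $n$.*

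Any contactomorphism of the sphere can be isotoped to be the identity near a point, and the complement of a point is the standard $\mathbb R^{2n+1}$ [Ge, Theorem 2.6.7 and Proposition 2.1.8]. This gives the first part of the next statement. For the second, identify the end of $\mathbb C^{n+1}$ with the standard end through the lift of $\psi$.

**Corollary 2.** *For the same $n$:*

1. *the group of compactly supported contactomorphisms of the standard $\mathbb R^{2n+1}$ is disconnected;*
2. *$(S^{2n+1},\xi_{std})$ has a Liouville filling whose completion admits no symplectomorphism to $\mathbb C^{n+1}$ that is the identity at infinity.*

Every Liouville filling of the standard sphere is diffeomorphic to the ball, by the Eliashberg–Floer–McDuff theorem [Mc]. The second part shows that this theorem has no symplectic version relative to the boundary.

The proof uses no holomorphic curves. If all contactomorphisms extend in a range of dimensions, then the normal invariant of symplectic $\mathbb R^{2n}$-bundles factors through a space with no even homotopy groups in that range. We construct bundles whose normal invariant admits no such factorization. The obstruction is found in the $K(2)$-local sphere at the prime 3.

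Several ingredients have precedents. Cotangent lifts of exotic families of diffeomorphisms are used in [DE], and symplectic Gromoll maps in [CKS]. Twisting an exotic structure by the framing of a sphere is Bredon's pairing [Br]. The method of producing periodic families of diffeomorphisms of $\mathbb R^6$ through smoothing theory comes from [CSS].

**Remark 3.** The argument gives no explicit value of $n$ or $C$. It does not determine the order of the classes found, nor whether they are smoothly trivial. In particular, we do not claim that they are formally trivial in the sense of [Gi].

## 2 Preliminaries

Section 2.1 associates a contactomorphism of the sphere to a loop of symplectomorphisms. Section 2.2 describes what follows if all these contactomorphisms extend. Section 2.3 constructs symplectic bundles with prescribed normal invariant, and Section 2.4 collects the homotopy theory we need.

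### 2.1 Contactomorphisms from loops

Let $\gamma=(\gamma_\theta)$ be a smooth loop in $\mathrm{Symp}_c(\mathbb R^{2n})$. Use polar coordinates $(r,\theta)$ on $\mathbb R^2$, and write $\lambda_0=\lambda+\frac12r^2d\theta$ on $\mathbb R^{2n}\times\mathbb R^2$. For $r>0$ put $\Gamma(y,r,\theta)=(\gamma_\theta(y),r,\theta)$. Then
$$\Gamma^*\lambda_0=\lambda_0+dS+H\,d\theta$$
for some compactly supported functions $S,H$ of $(y,\theta)$.

Choose $\chi(r)\in[0,1]$ with $|\chi'|\le1$, equal to $0$ for $r\le r_0$ and to $1$ for large $r$. Set
$$\lambda_\gamma=\lambda_0+d(\chi S)+\chi H\,d\theta,\qquad \Omega=d\lambda+d(\chi H\,d\theta).$$
The top power of $\Omega+Kr\,dr\wedge d\theta$ is proportional to $Kr+\chi'H$. For $r_0$ large, this form is therefore symplectic for every $K\ge1$.

Let $X_\gamma=(\mathbb R^{2n+2},d\lambda_\gamma)$. Outside a compact set, $\Gamma$ identifies $\lambda_\gamma$ with $\lambda_0$. We call $X_\gamma$ *standard* if some symplectomorphism $X_\gamma\to\mathbb C^{n+1}$ equals $\Gamma$ outside a compact set.

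**Lemma 4.** *For $r_0$ large, there is a contactomorphism $\psi_\gamma$ of $(S^{2n+1},\xi_{std})$ such that $X_\gamma$ is standard if $\psi_\gamma$ extends.*

*Proof.* Let $Z$ be the Liouville field of $\lambda_\gamma$. Let $v=\partial_\theta+w$, where $w$ is tangent to $\mathbb R^{2n}$ and $\iota_wd\lambda=\chi\,d_yH$. Then $\iota_vd\lambda_\gamma=-(r+\chi'H)\,dr$, so
$$(r+\chi'H)\,dr(Z)=\lambda_\gamma(v)=\tfrac12r^2+\lambda(w)+\chi\,(dS(v)+H).$$
The last two terms vanish for $r\le r_0$ and are bounded independently of $r_0$. Thus, for $r_0$ large, $dr(Z)>0$ wherever $r>0$.

The field $Z$ is radial on $\{r\le r_0\}$, and is radial in the chart $\Gamma$ outside a compact set. Hence it is complete, and every backward trajectory converges to the origin. Extending the identity near the origin by the Liouville flows gives a diffeomorphism $\Theta\colon\mathbb C^{n+1}\to X_\gamma$ with $\Theta^*\lambda_\gamma=\lambda_0$.

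Near infinity, $\Gamma\circ\Theta$ preserves $\lambda_0$, so it is the lift of a contactomorphism $\psi_\gamma$. If $\Psi$ is a symplectomorphism extending $\psi_\gamma$, then $\Psi\circ\Theta^{-1}$ equals $\Gamma$ near infinity. ∎

### 2.2 Symplectic structures standard at infinity

A *smoothing* of $\mathbb R^d$ is a smooth structure on the topological manifold $\mathbb R^d$ that is standard outside a compact subset of the open unit cube. A family over a manifold $\Delta$ is a smooth structure on $\Delta\times\mathbb R^d$, with the same support condition, for which the projection to $\Delta$ is a submersion. Families over simplices define the space of smoothings. The other spaces below are defined in the same way.

Comparing tangent bundles maps the space of smoothings to $\Omega^d(\mathrm{Top}(d)/O(d))$. For $d\ge5$ this map is a weak equivalence [KS, Essay V]. The construction is local, so it respects the action of the little cubes operad; see also [ST]. A compactly supported family over $\mathbb R^2$ has as total space a smoothing of $\mathbb R^{d+2}$. The tangent bundle of this total space is the vertical tangent bundle plus a trivial bundle, so the two resulting maps to $\mathrm{Top}/O$ are naturally adjoint.

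Let $\mathcal M_n$ be the space of smoothings of $\mathbb R^{2n}$ equipped with a symplectic form that is standard outside a compact subset of the cube. Let $\mathcal M_n^0$ be the component of the standard structure. By Moser's argument and the Alexander trick,
$$\mathcal M^0_n\simeq B\mathrm{Symp}_c(\mathbb R^{2n}).$$

Little $2n$-cubes with equal sides act on $\mathcal M_n^0$: when a structure is shrunk by $\varepsilon$, its form is multiplied by $\varepsilon^2$. By May's recognition principle [Ma], $\mathcal M^0_n\simeq\Omega^{2n}Y_n$ for a $2n$-connected space $Y_n$. Smoothing theory gives a map
$$\nu_n\colon Y_n\to\mathrm{Top}/O\to G/O .$$
For a bundle classified by $B\to\mathcal M_n^0$, the resulting map $\Sigma^{2n}B\to G/O$ is the normal invariant of a fibre homotopy trivialization that is standard outside a compact set.

Let $A_n$ be the $(2n+1)$-connected cover of $Y_n$.

**Lemma 5.** *If every contactomorphism of $S^{2n+1}$ extends, then $\nu_n|_{A_n}$ factors through $\nu_{n+1}$ up to homotopy.*

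*Proof.* Let $\mathcal G$ be the space of pairs consisting of:

* a smoothing of $\mathbb R^{2n}\times\mathbb R^2$ for which the projection $\pi$ to $\mathbb R^2$ is a submersion;
* a closed 2-form $\Omega$, symplectic on the fibres and equal to $d\lambda$ outside a compact subset of the cube, such that $\Omega+K\pi^*(\text{area})$ is symplectic for all $K\ge1$.

Restricting to the fibres, and taking $K=1$, give maps of algebras over little $(2n+2)$-cubes with equal sides:
$$\Omega^{2n+2}Y_n\simeq\Omega^2\mathcal M^0_n\longleftarrow\mathcal G\longrightarrow\mathcal M_{n+1}.$$

The left map is a weak equivalence, by Thurston's argument [Th]. To see this, first drop the condition involving $K$. A family of fibre forms is locally trivial, so a partition of unity gives fibrewise primitives that are standard outside a compact set. Extend them to a 1-form on the total space and differentiate. Thus closed extensions exist, and they form a convex set. The condition involving $K$ can then be restored on any compact family by shrinking the fibres, which replaces $\Omega$ by $\varepsilon^2\Omega$. Shrinking preserves the condition where it already holds.

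Consequently $\pi_0\mathcal G=\pi_1\mathrm{Symp}_c(\mathbb R^{2n})$, and the component of a loop $\gamma$ is sent to the component of $X_\gamma$. By Lemma 4, $X_\gamma$ is standard, so the Alexander trick places it in $\mathcal M^0_{n+1}$. Hence all of $\mathcal G$ maps to $\mathcal M_{n+1}^0$.

Delooping $2n+2$ times gives a map $A_n\to Y_{n+1}$. It commutes with the maps to $G/O$, by the adjointness noted above. ∎

**Proposition 6.** *Let $w<n$, and suppose that every contactomorphism of $S^{2m+1}$ extends for $n\le m<n+w$. Then $\nu_n$ factors up to homotopy through a $2n$-connected space $Z$ with $\pi_kZ=0$ for all even $k\le2n+2w$.*

*Proof.* Put $Z_n=Y_n$. Given a map $Y_m\to Z_m$, let $Z_{m+1}$ be the homotopy pushout of $Z_m\leftarrow A_m\to Y_{m+1}$. By Lemma 5, the maps to $G/O$ extend over each pushout.

All these spaces are $2n$-connected. In degrees $k<4n$ their homotopy groups are therefore stable, and satisfy Mayer–Vietoris. Assume inductively that $\pi_kY_m\to\pi_kZ_m$ is bijective for $2m<k<4n$. Then $\pi_kA_m\to\pi_kZ_m$ is bijective for $2m+2\le k<4n$, and its source vanishes for smaller $k$. So
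$$\pi_kZ_{m+1}=\begin{cases}\pi_kZ_m& k\le2m+1,\\ \pi_kY_{m+1}& 2m+2\le k<4n.\end{cases}$$
This continues the induction and shows that $\pi_{2m+2}Z_{m+1}=0$. Take $Z=Z_{n+w}$. ∎

### 2.3 Symplectic bundles from smooth bundles

Let $P$ be a finite pointed complex and $\alpha\colon\Sigma^5P\to U$ a map to the stable unitary group. The $J$-homomorphism gives a stable map $J(\alpha)\colon\Sigma^5P\to S^0$. If $\dim P\le2k$, it is represented by a map $\Sigma^{2k+12}P\to S^{2k+7}$, unique up to homotopy.

**Proposition 7.** *Let $\dim P\le2k$ and $n=k+6$. Let $B$ be a finite pointed complex, and $\sigma\colon\Sigma^{2k+8}B\to\mathrm{Top}(6)/O(6)$ a map with image $\bar\sigma$ in $G/O$. Then*
$$2\bar\sigma\circ(1\wedge J(\alpha))\colon\ \Sigma^{2k+8}B\wedge\Sigma^5P\to G/O$$
*factors through $\nu_n$ up to homotopy.*

*Proof.* The source is a suspension, so it suffices to prove this up to sign.

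*Cutting off cotangent lifts.* The map $\sigma$ classifies a family of smoothings $\mathbb R^6_b$, for $b\in\Sigma^{2k+2}B$. Its clutching function is a family of based loops $(\varphi_{t,c})_{t\in[0,1]}$ in $\mathrm{Diff}_c(\mathbb R^6)$, indexed by $c\in\Sigma^{2k}B$. Let $X_{t,c}$ be the generating vector fields.

Let $W$ be the complement of the zero section in $T^*\mathbb R^6$, with coordinates $(q,p)$. Consider the time-one map of the Hamiltonian $\rho(|p|)\langle p,X_{t,c}(q)\rangle$, where $\rho=0$ near $0$ and $\rho=1$ near infinity. This map is compactly supported in $W$, because $\varphi_{1,c}=\mathrm{Id}$. These maps are the clutching function of a bundle over $\Sigma^{2k+1}B$ with structure group $\mathrm{Symp}_c(W)$.

*The normal invariant on $W$.* Write $W=S^*\mathbb R^6\times\mathbb R=\mathbb R^6\times S^5\times\mathbb R$. The radial component of a cotangent lift can be scaled to zero, and any two cutoffs of a vector field are joined by linear interpolation. So the clutching function is smoothly homotopic to
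$$(\eta,r)\mapsto(S^*\varphi_{t(r),c}(\eta),r),$$
where $t(r)$ increases from $0$ to $1$. As a smooth bundle, the fibre over $b'\in\Sigma^{2k+1}B$ is therefore $\bigcup_rS^*\mathbb R^6_{(r,b')}$.

Now $S^*\mathbb R^6_b$ is the boundary of a tubular neighbourhood of the diagonal in $\mathbb R^6_b\times\mathbb R^6_b$. The identity homeomorphism to $\mathbb R^6\times\mathbb R^6$ induces a homotopy equivalence
$$S^*\mathbb R^6_b\to\mathbb R^6\times S^5,\qquad(q,q')\mapsto\Big(q,\frac{q'-q}{|q'-q|}\Big).$$
Its normal invariant is the restriction of that of the product smoothing, to which each factor contributes $\bar\sigma$. Hence our $W$-bundle has a compactly supported fibre homotopy trivialization whose normal invariant is $2\bar\sigma$, pulled back along the projection that forgets $S^5$.

*Thickening.* Regard $2k$ of the suspension coordinates as a base $\mathbb R^{2k}$, and apply Thurston's construction as in Lemma 5. After rescaling the base, we get a family of symplectic manifolds over $\Sigma B$. They are identified with $W\times\mathbb R^{2k}$ outside a compact set, and their normal invariant is the adjoint of the previous one.

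*Embedding.* Exchanging $q$ and $p$ gives $W=T^*(\mathbb R^6\setminus0)=T^*S^5\times T^*\mathbb R$. Thus a Liouville flow contracts $W\times\mathbb R^{2k}\subset\mathbb R^{2n}$ onto the isotropic sphere $S^5=\{q=0,\ |p|=1\}\times0$.

Since $\dim(S^5\times P)<2n-6$, we may assume that $\alpha$ takes values in $U(n)$. For the same reason, any two maps from $S^5\times P$ to the Stiefel manifold of 5-frames in $\mathbb R^{2n}$ are homotopic. We can therefore apply Gromov's parametric $h$-principle for subcritical isotropic embeddings [EM, Theorem 12.4.1], followed by the isotropic neighbourhood theorem. This gives symplectic embeddings $e_u$, for $u\in P$, of a neighbourhood of $S^5$ into $\mathbb R^{2n}$. Their derivative along $S^5$ is homotopic, as a family, to $\alpha$.

Contract the supports of our manifolds into this neighbourhood, rescale their forms, and insert them in $\mathbb R^{2n}$ by $e_u$. This defines a map $\Sigma B\wedge P_+\to\mathcal M_n^0$.

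The homotopy trivializations extend by the identity. So the normal invariant is $2\bar\sigma$ precomposed with the Pontryagin–Thom collapse $P_+\wedge S^{2n}\to S^{2n-5}$ of the framed spheres $e_u(S^5)$. The framing of the original sphere bounds, and that of $e_u(S^5)$ differs from it stably by $\alpha$. The collapse therefore represents $\pm J(\alpha)$. Restricting to the wedge summand $\Sigma B\wedge P$ and taking the adjoint gives the required map to $Y_n$. ∎

### 2.4 Chromatic homotopy theory

From now on, spaces and spectra are localized at 3. We write $L$ for $T(2)$-localization, $S_K$ for the $K(2)$-local sphere and $D$ for Spanier–Whitehead duality. The Smith–Toda complex $V(1)$ has cells in dimensions $0,1,5,6$. Its identity has order 3, and $BP_*V(1)=BP_*/(3,v_1)$. We use the following results.

**(F1)** [HSm, Ku2] The Bousfield–Kuhn functor $\Phi$ takes pointed spaces to $T(2)$-local spectra, preserves fibre sequences, and satisfies $\Phi\Omega^\infty=L$. If $F$ is finite of type at least 2, then
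$$[F,\Phi X]=\operatorname{colim}_s[\Sigma^sF,X],$$
where the colimit is taken along iterates of a $v_2$ self-map. Any map between such spectra commutes with suitable iterates. Since $\Phi(O)=0$, we have $\Phi(G/O)=\Phi(G)=LS^0$. So, for $s$ large and sufficiently divisible, a map of spaces $\Sigma^sF\to G/O$ determines a map $F\to S_K$.

**(F2)** [AM, AD, Ku1] For odd $q$, let $L(k)_q$ be the Steinberg summand of the Thom spectrum of $q$ copies of the reduced real regular representation over $B(\mathbb Z/3)^k$. The cofibre $C_q$ of $\Phi(S^q)\to LS^q$ lies in a cofibre sequence
$$\Sigma^{q-1}L\,L(2)_q\to C_q\to\Sigma^qL\,L(1)_q.$$
These sequences are compatible with double suspension, which induces the usual maps $L(k)_q\to L(k)_{q+2}$.

**(F3)** [St, Corollary 15 and Proposition 16] Let $E$ be Morava $E$-theory of height 2 and $\mathbb G$ its stabilizer group. There is a natural spectral sequence
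$$H^s(\mathbb G;E^tX)\Rightarrow S_K^{s+t}(X).$$
The *filtration* of a map $X\to S_K$ refers to this spectral sequence. For $X=E$, it is concentrated in $s=4$ and even $t$. The $K(2)$-localization of $BP$ is a retract of a localized wedge of copies of $E$ [HSa]. Hence every map $\Sigma^jBP\to S_K$ is null if $j$ is odd, and has filtration at least 4 if $j$ is even.

**(F4)** [Mi, HSt] For a countable spectrum $Y$, there is a $K(2)$-equivalence $\operatorname{colim}F_i\to Y$, where $(F_i)$ is a sequence of finite spectra of type at least 2. Every map from such a finite spectrum to $Y$ lifts to some $F_i$. The groups $[F_i,S_K]$ are finite.

Call a spectrum *odd* if its even homotopy groups vanish.

**Lemma 8.** *Let $X$ be a finite spectrum with only even-dimensional cells, and let $Y$ be odd. Then any composite $V(1)\wedge X\to Y\to S_K$ has filtration at least 4.*

*Proof.* Since $BP$ has only even cells, every class in $\pi_jY$ extends over $\Sigma^jBP$. So there is a map to $Y$ from a wedge of odd suspensions of $BP$ that is surjective on homotopy groups. Its cofibre $Y'$ has homotopy only in even degrees. By (F3), the map $Y\to S_K$ factors through $Y'$.

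The map $V(1)\wedge X\to Y$ is null on $S^0\wedge X$, so it descends to the quotient. In that quotient, the cells coming from the 1-cell and the 5-cell of $V(1)$ form a subcomplex with only odd cells. The composite to $Y'$ is null on this subcomplex. Thus $V(1)\wedge X\to Y'$ factors through $\Sigma^6X$.

Finally, $\Sigma^6X\to Y'$ extends over $\Sigma^6X\wedge BP$, because the obstructions lie in odd homotopy groups of $Y'$. This last spectrum is a wedge of even suspensions of $BP$, and (F3) applies. ∎

## 3 Contactomorphisms that do not extend

We now prove Theorem 1. Take $P=\mathbb{CP}^{90}$. Let $\alpha\colon\Sigma^5P\to U$ correspond to the class
$$(\mathcal L_1-1)(\mathcal L_2-1)(\mathcal L_3-1)(\mathcal L-1)\in\widetilde K^0(S^2\wedge S^2\wedge S^2\wedge P),$$
where $\mathcal L_i$ and $\mathcal L$ are the Hopf bundles. There are four steps.

1. We construct a $v_2$-periodic family of smoothings of $\mathbb R^6$.
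2. We show that its product with $J(\alpha)$ has filtration exactly 2.
3. We deduce from Lemma 8 a finite obstruction to factoring this product through a space without even homotopy groups.
4. We compare this obstruction with Propositions 6 and 7.

### Step 1. A periodic family of smoothings

Let $a\colon\mathbb R^3\to SO(3)$ and $b\colon\mathbb R^6\to SO(3)$ be compactly supported maps. Consider the commutator of the two diffeomorphisms
$$(u,v,s)\mapsto(u,a(u)v,s),\qquad(u,v,s)\mapsto(b(v,s)u,v,s)$$
of $\mathbb R^3\times\mathbb R^3\times\mathbb R^3$. It is compactly supported, and defines the Milnor plumbing pairing. Frank [Fr] showed that, for generators $a,b$, the associated homotopy 10-sphere has 3-local normal invariant $\pm\beta_1\in\pi_{10}(G/O)$.

The commutator preserves $s$. So it comes from an element of $\pi_3\mathrm{Diff}_c(\mathbb R^6)=\pi_{10}(\mathrm{Top}(6)/O(6))$. This element depends additively on $b\in\pi_6SO(3)=\mathbb Z/12$, so it has order 3 after localization. It therefore extends to a map
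$$M=S^{10}\cup_3e^{11}\to\mathrm{Top}(6)/O(6).$$
Since $\pi_{10}BO$ and $\pi_{11}BO$ vanish at 3, the composite to $G/O$ lifts to $G$. It corresponds to a stable map $\bar\beta\colon M\to S^0$ extending $\pm\beta_1$.

**Lemma 9.** *There is a finite spectrum $T$, obtained from $S^0$ by attaching cells of dimensions congruent to 2 modulo 4, such that the composite*
$$\Sigma^3V(1)\wedge DT\to\Sigma^3V(1)\to S^9\to LS^9$$
*lifts to $\Phi(S^9)$. Here the first map is dual to $S^0\to T$, and the second is the projection to the top cell.*

*Proof.* Put $B(2)=v_2^{-1}BP/(3,v_1)$. The $B(2)$-cohomology of each Thom spectrum in (F2) is $B(2)^*[x_1,\dots,x_k]/(x_i^9)$ times a Thom class, and the homology is dual to it. The element $-1\in GL_k(\mathbb F_3)$ conjugates all the line bundles involved, so it acts by $(-1)^j$ in degree $2j$. It acts trivially on the Steinberg summand. Hence $B(2)_*L(k)_q$ is concentrated in degrees divisible by 4.

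For $k=1$, the cohomology of the summand is spanned by the odd powers of $x_1$ times the Thom class. The map $L(1)_1\to L(1)_9$ multiplies by $x_1^8$, so it is zero in $B(2)$-homology.

Let $A=D(\Sigma^3V(1))\wedge C_9=\Sigma^{-9}V(1)\wedge C_9$. Let $o\in\pi_0A$ be the obstruction to lifting $\Sigma^3V(1)\to LS^9$ to $\Phi(S^9)$. By (F2), $BP_*A$ is concentrated in degrees $0$ and $3$ modulo 4, and $BP_0A$ injects into $B(2)_0L(1)_9$. Compatibility with suspension shows that $LS^9\to\Sigma^9L\,L(1)_9$ factors through $\Sigma^9L\,L(1)_1$. So $o$ has zero image in $BP_0A$.

Let $I$ be the fibre of $S^0\to BP$. Its cells have dimension $3$ modulo 4, so $BP_0(I\wedge A)=0$ and $BP_0(I^{\wedge2}\wedge A)=0$. Consequently $o$ lifts to $I^{\wedge3}\wedge A$. It therefore vanishes after smashing with the cofibre of $I^{\wedge3}\to S^0$, and hence with a finite subcomplex $T$ of this cofibre. The cells of $T$ are as stated. ∎

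Put $V=\Sigma^5V(1)\wedge DT$ and $M'=S^1\cup_3e^2$, so that $M=S^9\wedge M'$. Since the identity of $V(1)$ has order 3, the projection $\Sigma^3V(1)\wedge M'\to\Sigma^5V(1)$ has a section. Together with Lemma 9 and the assembly map, this gives
$$\sigma\colon V\to\Phi(S^9)\wedge M'\to\Phi(M)\to\Phi(\mathrm{Top}(6)/O(6)).$$
The induced map $\sigma_K\colon V\to S_K$ is the composite
$$V\to\Sigma^5V(1)\to M\xrightarrow{\ \bar\beta\ }S^0\to S_K,$$
in which the second map has degree one on the top cell.

### Step 2. A non-zero class in filtration two

Set $Q=V\wedge\Sigma^5P$ and $\vartheta=2\sigma_K\wedge J(\alpha)\colon Q\to S_K$.

**Lemma 10.** *The map $\vartheta$ has filtration exactly 2.*

*Proof.* Both factors have filtration at least 1, so $\vartheta$ is represented in $H^2(\mathbb G;E^{-2}Q)$ by the product of their classes. Since $E^*Q$ is even, no differential hits this group. It suffices to show that the product is non-zero. The comodule $BP_*$ splits off $BP_*T$ by degrees modulo 4, so we may omit $DT$. Smashing with $V(1)$ reduces the coefficients modulo $(3,v_1)$.

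*The two cocycles.* Let $\oplus$ be the Honda formal group law over $\mathbb F_9$, with $[3](x)=x^9$. Its invariant differential is $dx$. Thus $(x\oplus y)-x-y$ is a series in $x^3,y^3$. It is divisible by $x^3y^3$ and has no terms of degree less than 9.

We restrict to the group $\mathbb S$ of strict automorphisms, and map the coefficient module into $R/x^{91}$, where $R=\mathbb F_9[[x]]$. An element $g\in\mathbb S$ acts on $x$ by a series
$$g(x)=x+t(g)x^3+\cdots,\qquad g'(x)=1,$$
and $t\colon\mathbb S\to\mathbb F_9$ is a homomorphism.

The group $\mathrm{Ext}^{1,12}(BP_*,BP_*/3)$ is spanned by $h_1$ and $v_1^2h_0$. Their Bocksteins are $\pm\beta_1$ and $0$, and $h_1$ is represented by $t_1^3$ modulo $v_1$ [Ra]. So $\bar\beta$ gives the cocycle $\pm t^3$.

The cofibre of $J(\alpha)$ is the Thom spectrum of the virtual bundle defining $\alpha$. So, up to sign, its cocycle is $g\mapsto g(\tau)/\tau-1$, where $\tau$ is the Thom class. For a single line bundle this ratio $g(\tau)/\tau$ is $f(x)=g(x)/x$. Each factor $\mathcal L_i-1$ applies the invariant derivation $d/dx$ to $\log f$. In characteristic 3 we have $(f'/f)''=-(f'/f)^3$, so the cocycle is
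$$j(g)=(f'/f)''=x^{-3}-g(x)^{-3}\in xR .$$
We must show that $j\cup t^3$ is non-zero in $H^2(\mathbb S;R/x^{91})$.

*Reduction to an equation.* Suppose that $j\cup t^3=dz$. The group $\mathbb F_9^\times$ acts on cochains by rescaling $x$. Under this action $j$ has the character of $x^{-3}$, and $t^3$ that of $x^{-6}$. By averaging, we may assume that $z$ has the character of $x^{-9}$.

Consider the two elements
$$c(x)=[4](x)=x\oplus x^9,\qquad g(x)=x\oplus x^3=x+x^3+O(x^{15}).$$
The element $c$ is central, $t(c)=0$, and $t(g)=1$. Evaluate $j\cup t^3=dz$ on $(c,g^{-1})$ and on $(g^{-1},c)$, and subtract. With $y=\pm z(c)$, this gives
$$(c-1)x^{-3}\equiv(g^{-1}-1)y\pmod{(c-1)R+x^{91}R}.\tag{1}$$
Only exponents congruent to 7 modulo 8 occur in $y$.

For $e=7,15,31,39,55,63$, the series $(c-1)x^{e-8}$ has order exactly $e$, and all its exponents are 7 modulo 8. Subtracting a multiple of it from $y$ preserves (1), because $(g^{-1}-1)x^{e-8}\in R$. We may therefore assume that
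$$y=y_{23}x^{23}+y_{47}x^{47}+y_{71}x^{71}+O(x^{79}).$$

*Four residues.* Following an idea of Sen [Se], we use a partial norm. We have
$$c(x)=x+x^9+O(x^{33}),\qquad c^2(x)=x-x^9+O(x^{33}),\qquad c^3(x)=x+x^{81}+\cdots.$$
Hence $N=x\,c(x)\,c^2(x)$ satisfies
$$N=x^3\big(1-x^{16}+O(x^{32})\big),\qquad c(N)/N=1+x^{80}+\cdots.$$
For $m=10,22,30,26$, it follows that $(c^{-1}-1)N^{-m}$ has order $50,14,150,2$ respectively.

Define $\ell_m(f)=\operatorname{Res}(fN^{-m}dx)$ for these four values of $m$. The residue is invariant under $\mathbb S$, so each $\ell_m$ vanishes on $(c-1)R+x^{91}R$. On the left side of (1), $\ell_m$ gives the coefficient of $x^2$ in $(c^{-1}-1)N^{-m}$. Thus (1) implies
$$\operatorname{Res}\big(y\,(g-1)N^{-m}\,dx\big)\ \begin{cases}=0& m=10,22,30,\\ \ne0& m=26.\end{cases}$$
We use these conditions in turn.

* We have $(g-1)N^{-10}=-x^{-24}+\cdots$. Hence $y_{23}=0$.
* We have $N^{-22}=x^{-66}+22x^{-50}+O(x^{-34})$. The coefficient of $x^{-48}$ in $(g-1)N^{-22}$ is therefore $\binom{-22}{3}+22\cdot(-50)=-3124$, which is non-zero modulo 3. Hence $y_{47}=0$.
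* Cubing the first expansion gives $(g-1)N^{-30}=-x^{-72}+\cdots$. Hence $y_{71}=0$.
* Now $y=O(x^{79})$, while $(g-1)N^{-26}$ has a pole of order at most 72. So the residue for $m=26$ vanishes.

The last point is a contradiction. ∎

### Step 3. A finite obstruction

By (F1), for large $s$ divisible by some even integer, $\sigma$ is represented by a map of spaces $\sigma_s\colon\Sigma^sV\to\mathrm{Top}(6)/O(6)$. The map
$$\vartheta_s=2\bar\sigma_s\circ(1\wedge J(\alpha))\colon\Sigma^sQ\to G/O$$
then represents $\vartheta$.

**Lemma 11.** *There are an even integer $d>0$ and a finite spectrum $Q^+$, obtained from $Q$ by attaching odd-dimensional cells, such that $\vartheta_s$ does not extend over $\Sigma^sQ^+$ for any large multiple $s$ of $d$.*

*Proof.* Attach odd-dimensional cells to $Q$ so as to kill all its even homotopy groups, and call the resulting odd spectrum $Y$. We have $Q=V(1)\wedge\Sigma^{10}(DT\wedge P)$, and the second factor has only even cells. By Lemmas 8 and 10, $\vartheta$ does not factor through $Q\to Y$.

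Choose $(F_i)$ as in (F4), with a lift $Q\to F_1$. Suppose that $\vartheta$ factors through every $Q\to F_i$. The sets of such factorizations are finite and non-empty, so a compatible choice exists. It gives a map $\operatorname{colim}F_i\to S_K$ restricting to $\vartheta$. Since $S_K$ is $K(2)$-local, this map extends to $Y$, which is impossible.

So $\vartheta$ does not factor through $Q\to F$ for some $F=F_i$. Choose a finite subcomplex $Q^+\subset Y$ containing $Q$, large enough that the inclusion factors up to homotopy as $Q\to F\to Q^+$.

Choose $d$ so that $Q\to F$ commutes with $v_2$ self-maps of degree $d$. For large multiples $s$ of $d$, all these maps are represented by maps of spaces after $s$ suspensions. An extension of $\vartheta_s$ over $\Sigma^sQ^+$ would give a map $\Sigma^sF\to G/O$. By (F1), this would factor $\vartheta$ through $F$. ∎

### Step 4. Proof of Theorem 1

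Fix an even integer $s_0$ for which $\Sigma^{s_0}V$ is the suspension spectrum of a finite complex $B$. Fix $w>0$ with $2w\ge s_0+\dim Q^+$. For a large multiple $s$ of $d$, define $k$ and $n$ by
$$s=s_0+2k+8,\qquad n=k+6 .$$
Then $\Sigma^sV=\Sigma^{2k+8}B$, and we have $2k\ge\dim P$ and $n>w$. By Proposition 7, $\vartheta_s$ factors through $\nu_n\colon Y_n\to G/O$.

Suppose that every contactomorphism of $(S^{2m+1},\xi_{std})$ extends for $n\le m<n+w$. By Proposition 6, $\vartheta_s$ factors through a space $Z$ whose even homotopy groups vanish up to degree $2n+2w$.

The space $\Sigma^sQ^+$ is obtained from $\Sigma^sQ$ by attaching cells of odd dimension at most $s+\dim Q^+\le 2n+2w$. The map $\Sigma^sQ\to Z$ therefore extends over $\Sigma^sQ^+$, and so does $\vartheta_s$. This contradicts Lemma 11.

Hence, for some $m$ with $n\le m<n+w$, the standard sphere $S^{2m+1}$ has a contactomorphism that does not extend. As $s$ varies, $n$ runs through all large terms of an arithmetic progression of difference $d/2$, while $w$ stays fixed. These $m$ therefore have bounded gaps, which proves Theorem 1. ∎
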